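\documentclass[twoside,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\def\ge{\geqslant}
\def\le{\leqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Boltzmann equation for an explicit potential]{The linear Boltzmann equation for Schr\"odinger evolution with an explicit non-random potential}
\author{Claude}
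\date{Autonomous unpublished manuscript}

\begin{abstract}
We write down a bounded potential on $\R^d$, $d\ge2$, for which the weak coupling limit of the Schr\"odinger evolution is the linear Boltzmann equation at all kinetic times. Neither randomness nor damping is used. The initial data are arbitrary up to a generic shift in phase space. The same limit holds, along a sequence of coupling constants, for the skew-shift potential with a Baire generic frequency.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

The subject of this paper is multiple scattering by a weak oscillating potential that is not random. For $d\ge 2$ and a large parameter $T$, consider
\begin{equation}\label{H}
H=H_0+T^{-\gamma}V,\qquad H_0=-\tfrac12\Delta,\qquad V(x)=\sum_{n\in\Z^d}v_n\,u(x-n)
\end{equation}
in $L^2(\R^d)$. The coefficients $v_n$ are real and bounded. The profile $u$ is any real measurable function with $|u(x)|\le C_N(1+|x|)^{-N}$ for all $N$, for instance the indicator of the unit cube. We follow $e^{-isH}$ for times $s\sim T$. By Duhamel's formula, $\|e^{-isH}-e^{-isH_0}\|\lesssim T^{1-\gamma}$ for such times, so the potential is invisible when $\gamma>1$.

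For random potentials the critical exponent is $\gamma=\frac12$, and the limit $T\to\infty$ with this exponent is called the weak coupling limit. Spohn \cite{Sp} for short times, and Erd\H{o}s and Yau \cite{EY} for all times, proved that for Gaussian potentials it is given by the linear Boltzmann equation. See \cite{Ch} for self-averaging and \cite{BDH2,ESY,He} for longer time scales.

Much less is known without randomness. Denisov \cite{De} considered a one-dimensional time-dependent model of the planar problem. He showed that any oscillating potential of size $T^{-\gamma}$, $\gamma>\frac{23}{24}$, is still invisible for essentially arbitrary low-frequency data and most values of a parameter. The stationary problem behind that work cannot be settled by the size of the potential alone: Becker and Yang \cite{BY} disproved Simon's $L^2$ conjecture. The Boltzmann equation has been derived for non-random quantum models after adding an artificial damping \cite{Ca,Gr}. For a fixed periodic potential it is not expected to hold; see \cite{GS} for weak coupling and \cite{GM} for low density. The skew-shift sequence $\cos(2\pi\alpha n^2)$ is the standard candidate for random-like behavior, but the weak coupling regime has been hard to reach even for $d=1$ \cite{BGS,HLS}. We know of no earlier explicit potential for which the weak coupling limit is proved to be the Boltzmann equation.

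From now on $\gamma=\frac12$. Put $E=|p|^2/2$, $E'=|p'|^2/2$, and let
\[
\sigma(p,p')=(2\pi)^{1-d}\,|\widehat u(p-p')|^2\,\delta(E-E')
\]
be the collision kernel that Fermi's golden rule assigns to independent $v_n$ of mean zero and variance one. Given a smooth bounded density $\varrho\ge0$, let $\cS_ta$ be the solution of the linear Boltzmann equation for observables,
\begin{equation}\label{Bol}
\partial_ta=p\cdot\nabla_xa+\mathcal Ca,\qquad \mathcal Ca(x,p)=\varrho(x)\int\sigma(p,p')\bigl(a(x,p')-a(x,p)\bigr)dp'.
\end{equation}
The semigroup $\cS_t$ is contractive in $L^2$ and $L^\infty$, conserves $|p|$, and preserves the class $\cD:=C_c^\infty(\R^d\times(\R^d\setminus\{0\}))$. Let $\Op(a)$ be the Weyl quantization of $a(x/T,p)$, and set
\[
\Err(t,a):=e^{iTtH}\Op(a)e^{-iTtH}-\Op(\cS_ta).
\]
We measure this operator on the phase space shifts $f_{x,\xi}(y):=e^{i\xi\cdot y}f(y-Tx)$ of an arbitrary function:
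\[
\|Y\|_*:=\sup_{\|f\|_{L^2}=1}\Bigl(\iint_{\R^{2d}}|\la Yf_{x,\xi},f_{x,\xi}\ra|^2dx\,d\xi\Bigr)^{1/2}.
\]
We say that {\it the Boltzmann limit holds with density $\varrho$} if
\begin{equation}\label{BL}
\lim_{T\to\infty}\ \sup_{0\le t\le t_0}\|\Err(t,a)\|_*=0\qquad\text{for all }a\in\cD,\ t_0>0.
\end{equation}
In our main result, the potential does not depend on $T$.

\begin{theorem}\label{t1}
Take a real $\phi\in C_c^\infty(\R^d\setminus\{0\})$ with $\sum_{j\in\Z}\phi^2(4^{-j}x)=1$ for $x\ne0$, and let
\begin{equation}\label{expl}
v_n=\sqrt2\,\sum_{j\ge1}\phi(4^{-j}n)\cos\frac{2\pi|n|^2}{P_j},\qquad P_j=2^{\,2j-\lfloor\sqrt j\rfloor}.
\end{equation}
Then, for every $d\ge2$ and every profile $u$, the Boltzmann limit holds with $\varrho=1$.
\end{theorem}

The second theorem concerns the skew-shift.

\begin{theorem}\label{t2}
Let $d\ge2$ and $v_n=\sqrt2\cos(2\pi\alpha|n|^2)$.

{\rm (a)} The Boltzmann limit holds with $\varrho=1$ if $\alpha=\alpha_0+1/P$, where $\alpha_0$ is a fixed dyadic rational and $P=P(T)$ is a power of two such that
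\begin{equation}\label{P}
(\log T)^4\le T/P\le T^{o(1)}.
\end{equation}

{\rm (b)} For every $\alpha$ in a dense $G_\delta$ subset of $\R$, there is a sequence $T_k\to\infty$ along which the Boltzmann limit holds with $\varrho=1$.
\end{theorem}

\noindent{\bf Remark.} Let $f$ be any unit vector; it may depend on $T$ and on $V$. Fix $t$ and $a$. By \eqref{BL} and Chebyshev's inequality, for all $(x,\xi)$ outside a set of measure $o(1)$, the Wigner transform of $e^{-iTtH}f_{x,\xi}$, tested against $a$, is within $o(1)$ of the Boltzmann evolution of the initial Wigner transform. Section~\ref{s5} shows that an exceptional set is unavoidable. For mixed states with a smooth phase space density $b\in\cD$ there is no exceptional set: \eqref{BL} and \eqref{aw} below give
\[
\lim_{T\to\infty}\Bigl(\frac{2\pi}T\Bigr)^d\Tr\Bigl(\Op(a)\,e^{-iTtH}\Op(b)\,e^{iTtH}\Bigr)=\iint(\cS_ta)\,b\,dx\,dp .
\]

\noindent{\bf Remark.} The potential in Theorem~\ref{t2}(a) is periodic, and its period is much shorter than the mean free path $\sim T$. Our method needs the upper bound in \eqref{P}, and it says nothing about Lebesgue typical $\alpha$. We do not obtain a rate of convergence.\smallskip

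\noindent{\bf Remark.} By Poisson summation, our potentials are arrays of overlapping thin lenses of size $\sim P$. A chain of collisions with separated lenses has a kernel too spread out to influence macroscopic observables. This geometric fact replaces independence. From \cite{De} we take the scheme of cutting time into short intervals and combining unitarity with a bound on the one-collision operator. The dyadic form of this scheme used below is the non-commutative sewing lemma of rough path theory \cite{FPM,Gu}; for related arguments in kinetic problems see \cite{BDH1,GS}. The recursion \eqref{wick} is the one that characterizes operator-valued semicircular systems in free probability \cite{Spe}. In acoustics, quadratic residues have been used to scatter waves diffusely since the work of Schroeder \cite{Sch}.\smallskip

In Section~\ref{s2}, we state a general theorem, decompose the potential into lenses, and formulate the main estimate. That estimate is proved in Section~\ref{s3}. Section~\ref{s4} treats an arbitrary number of collisions and completes the proofs. Section~\ref{s5} exhibits exceptional data. The appendix contains an oscillatory integral bound and two cutoff arguments.\bigskip

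{\bf Some notation:}\smallskip

$\bullet\quad$ $\widehat u(q)=\int u(x)e^{-iq\cdot x}dx$ and $\la x\ra=(1+|x|^2)^{1/2}$. For symbols, the hat refers to the variable $x$.

$\bullet\quad$ $T$ tends to infinity along an arbitrary sequence and is always assumed large. We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $T$, and $A\lessapprox B$ if $A\le C_\epsilon T^\epsilon B$ for all $\epsilon>0$. An exponent $N$ can be taken arbitrarily large.

$\bullet\quad$ We fix $t_0$. All time intervals $I$ lie in $[0,t_0]$. We put $h=|I|$ and $\mu_h(s)=h\la hs\ra^{-1}$.

$\bullet\quad$ $Y(p,p')$ is the kernel of an operator $Y$ on the Fourier side, and
\[
q=p-p',\qquad m=(p+p')/2,\qquad \omega=E-E'=q\cdot m.
\]
Thus $V$ has kernel $(2\pi)^{-d}\widehat V(q)$, and $\Op(a)$ has kernel $(T/2\pi)^d\,\widehat a(Tq,m)$.

$\bullet\quad$ $\tau=(2\pi/T)^d\Tr$ and $\|Y\|_s=\tau(|Y|^s)^{1/s}$, while $\|Y\|$ is the operator norm. These norms are unitarily invariant and obey H\"older's inequality. The symbol $O_s(\delta)$ denotes an operator with $\|\cdot\|_s\lesssim\delta$. The projections onto $f_{x,\xi}$ integrate to $(2\pi/T)^d$, so
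\[
\|Y\|_*\le\|Y\|_2.
\]

$\bullet\quad$ We use standard semiclassical facts \cite{Zw}. For $a,b\in L^2$, one has $\|\Op(a)\|_2=\|a\|_{L^2}$ and $\tau(\Op(a)\Op(b))=\iint ab$. For $a,b\in C_c^\infty$, one has $\|\Op(a)\Op(b)-\Op(ab)\|_2\to0$. If $f$ is the normalized Gaussian of width $T^{1/2}$, then
\begin{equation}\label{aw}
(T/2\pi)^d\iint b(x,\xi)\la\,\cdot\,,f_{x,\xi}\ra f_{x,\xi}\,dx\,d\xi=\Op(b_T),
\end{equation}
where $b_T\to b$ in the Schwartz class. Consequently, $\|\Op(b)\|\le\|b\|_{L^\infty}+o(1)$ and $\|\Op(b)\|_1\le\|b\|_{L^1}+o(1)$.

\section{The main estimate and the decomposition into lenses.}\label{s2}

Both results of the introduction will be deduced from the next one.

\begin{theorem}\label{t3}
Fix finitely many distinct pairs $(\theta_j,\beta_j)$, where $\theta_j\in\{1,\frac12,\frac14,\dots\}$ and $\beta_j\in[0,1)^d$ has dyadic rational coordinates. Let $P$ be a power of two that satisfies \eqref{P}. Let $\phi_j$ be complex-valued functions that may depend on $T$ and converge in $C_c^\infty(\R^d)$. If
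\[
v_n=\sqrt2\operatorname{Re}\sum_j\phi_j(n/T)\exp\Bigl(2\pi i\Bigl(\frac{|n|^2}{\theta_jP}+\beta_j\cdot n\Bigr)\Bigr),
\]
then the Boltzmann limit holds with $\varrho=\lim_{T\to\infty}\sum_j|\phi_j|^2$.
\end{theorem}

The $\phi_j$ may tend to zero. So these potentials are invisible for every $\gamma>\frac12$, just as random ones are.

\subsection{Lenses.} Put $L=P/4\pi$ and $M=T/L$. By \eqref{P}, $M\lessapprox1$. To an index $\nu=(j,\pm)$ we attach
\[
\ell_\nu=\pm\theta_jL,\qquad \Gamma_\nu=2\pi\theta_jL(\Z^d-\beta_j),\qquad \bar\nu=(j,\mp),
\]
and we set $\phi_{(j,+)}=\phi_j$, $\phi_{(j,-)}=\overline{\phi_j}$. A {\it lens} is a pair $z=(\nu,y)$ with $y\in\Gamma_\nu$, and its conjugate is $\bar z=(\bar\nu,y)$. We write $\ell,y$ for the parameters of $z$ and $\ell',y'$ for those of $z'$. Since the pairs $(\theta_j,\beta_j)$ are distinct, $z'\ne\bar z$ implies that
\begin{equation}\label{dich}
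\text{either}\quad|\ell+\ell'|\gtrsim L,\qquad\text{or}\quad\ell'=-\ell\ \text{ and }\ |y-y'|\gtrsim L.
\end{equation}
The lattice $\Gamma=2\pi L\Z^d$ acts on lenses by translation, with $O(1)$ orbits.

Define $\widetilde V$ by replacing each $\phi_\nu$ with $\widetilde\phi_\nu=\exp(-i\ell_\nu\Delta/(2T^2))\phi_\nu$. This potential is real, $\|\widetilde V\|_{L^2}\lesssim T^{d/2}$, and $\|V-\widetilde V\|_{L^\infty}\lesssim T^{-1}$. For large $T$ we have $|y|^2/(2\ell)\in2\pi\Z$ for every lens, because $P$ is a large power of two. Hence Poisson summation and completion of the square give
\begin{align*}
\sum_n\widetilde\phi_\nu(n/T)\,e^{i|n|^2/(2\ell)\pm2\pi i\beta_j\cdot n-iq\cdot n}
&=\sum_{y\in\Gamma_\nu}\int\widetilde\phi_\nu(x/T)\,e^{i|x-y|^2/(2\ell)-iq\cdot x}dx\\
&=(2\pi i\ell)^{d/2}\sum_{y\in\Gamma_\nu}e^{-i\ell|q|^2/2-iq\cdot y}\,\phi_\nu\Bigl(\frac{y+\ell q}T\Bigr),
\end{align*}
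where $(2\pi i\ell)^{d/2}=|2\pi\ell|^{d/2}e^{\pm i\pi d/4}$.

Fix a small $\kappa>0$ and let $\cA=\{\kappa<|p|<1/\kappa\}$. Take a radial $\chi\in C_c^\infty(\cA)$ with $0\le\chi\le1$ and $\chi=1$ for $2\kappa\le|p|\le1/(2\kappa)$. Regard $\chi$ as a Fourier multiplier and put
\[
\widetilde H=H_0+T^{-1/2}\chi\widetilde V\chi .
\]
Replacing $V$ by $\widetilde V$ changes the propagator by $O(T^{-1/2})$ in norm. By Lemma~\ref{cut}(a), inserting $\chi$ changes $\Err(t,a)$ by at most $C\kappa+o(1)$ in $\|\cdot\|_2$, with $C$ independent of $\kappa$. So it is enough to prove \eqref{BL} for $\widetilde H$, for each fixed small $\kappa$, assuming that $\chi=1$ on the support of $a$. Until the end of the proof of Theorem~\ref{t3}, constants may depend on $\kappa$, and a {\it symbol} is an element of $C_c^\infty(\R^d\times\cA)$.

\subsection{Collision operators.} An {\it amplitude} is a collection $F=(F_\nu(t,x,p,p'))_\nu$ of functions that may depend on $T$ and converge in $C_c^\infty(\R\times\R^d\times\cA\times\cA)$. In particular, they have a common compact support. Let $V_z^F(t)$ be the operator with kernel
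\begin{equation}\label{ker}
c_z\,e^{-i\ell|q|^2/2-iq\cdot y+iTt\omega}F_\nu(t,y/T,p,p'),\qquad c_z=(2\pi)^{-d}\,T^{1/2}(2\pi i\ell)^{d/2}.
\end{equation}
It vanishes for all but $O(M^d)$ lenses. Its adjoint is $V_{\bar z}^{F^*}(t)$, where $F^*_{\bar\nu}(t,x,p,p')=\overline{F_\nu(t,x,p',p)}$. The one-collision and two-collision operators are
\[
Q^I_z[F]=\int_IV_z^F(t)\,dt,\qquad D^I_{zz'}[F,G]=\iint_{t,t'\in I,\ t'<t}V_z^F(t)V_{z'}^G(t')\,dt'dt .
\]
When the lenses are omitted from the notation, we sum over all of them.

The propagator in the interaction picture, $W_{[s,t]}=e^{iTtH_0}e^{-iT(t-s)\widetilde H}e^{-iTsH_0}$, solves $i\partial_tW=\mathcal V(t)W$. By the computation above,
\[
\mathcal V(t)=T^{1/2}e^{iTtH_0}\chi\widetilde V\chi e^{-iTtH_0}=\sum_zV_z^{F^\circ}(t),
\]
where
\[
F_\nu^\circ=2^{-1/2}\chi(p)\chi(p')\,\widehat u(q)\,\phi_\nu(x+\ell_\nu q/T).
\]
After a cutoff in $t$ outside $[0,t_0]$, this is an amplitude, and $(F^\circ)^*=F^\circ$. We abbreviate $Q^I=Q^I[F^\circ]$ and $D^I=D^I[F^\circ,F^\circ]$.

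\begin{theorem}[The main estimate]\label{main}
Let $\varepsilon=(M^{-1}\log T)^{1/2}$. Uniformly in $I$,
\[
\|Q^I\|_2\lesssim h^{1/2},\qquad \|D^I\|_2\lesssim h+\varepsilon h^{1/2}.
\]
\end{theorem}

It follows from Lemmas \ref{one}, \ref{near} and \ref{far}, which occupy the next section.

\section{Interaction of waves with lenses.}\label{s3}

We call two lenses {\it near}, and write $z\sim z'$, if $|y-y'|\le100\kappa^{-3}L$. Otherwise they are {\it far}. Each lens is near $O(1)$ lenses. We split $D^I=D^I_{\rm near}+D^I_{\rm far}$ accordingly.

Sums over an orbit of $\Gamma$ will be computed by Poisson's formula
\begin{equation}\label{poi}
\sum_{\gamma\in\Gamma}e^{-iq\cdot\gamma}B(\gamma/T)=(M/2\pi)^d\sum_{\xi\in L^{-1}\Z^d}\widehat B(T(q-\xi)).
\end{equation}
For $\xi\in L^{-1}\Z^d$, let $d\Lambda_\xi=T^d\la T(q-\xi)\ra^{-N}dq$ on $\{|q|\le2/\kappa\}$. The $\xi$ with $|\xi|>3/\kappa$ give negligible contributions below. Since $d\ge2$, we have $T\le L^d$ and
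\begin{equation}\label{lam}
\int\frac{d\Lambda_\xi}{|q|}\lesssim\frac1{|\xi|+T^{-1}},\qquad\sum_\xi\int\frac{d\Lambda_\xi}{|q|}\lesssim L^d.
\end{equation}
We decompose $m=(m_\parallel,m_\perp)$ along and across $q$, and note that
\begin{equation}\label{slab}
\int\mu_h(T\omega)^2\,dm_\parallel\lesssim\frac h{T|q|}.
\end{equation}

\subsection{One collision.} For a symbol $a$, define the amplitudes $aF=a(x-tp,p)F$ and $Fa=a(x-tp',p')F$.

\begin{lemma}\label{one}
We have $\|Q^I[F]\|_2\lesssim h^{1/2}$. If the kernel is restricted to $|p\cdot p'|\le\delta$, the bound becomes $\delta^{1/4}h^{1/2}$. Moreover,
\begin{equation}\label{mod}
\|\Op(a)Q^I[F]-Q^I[aF]\|_2\to0,\qquad\|Q^I[F]\Op(a)-Q^I[Fa]\|_2\to0.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{poi}, the kernel is $\lesssim T^{1/2}L^{d/2}M^d\mu_h(T\omega)\sum_\xi\la T(q-\xi)\ra^{-N}$. The last sum is $O(1)$, so \eqref{lam} and \eqref{slab} give
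\[
\|Q^I[F]\|_2^2\lesssim TL^{-d}\sum_\xi\iint_{|m|\le1/\kappa}\mu_h(T\omega)^2dm\,d\Lambda_\xi\lesssim h.
\]
For a given support, the constant in the bound for the norm is proportional to a fixed $C^k$ norm of $F$. Since $p\cdot p'=|m|^2-|q|^2/4$, the condition $|p\cdot p'|\le\delta$ confines $m_\perp$ to a set of measure $O(\delta^{1/2})$. This proves the second claim.

In \eqref{mod} we can replace $\Op(a)$ by the operator with kernel $(T/2\pi)^d\widehat a(Tq,p)$, which differs from it by $O(1/T)$ in norm. By \eqref{ker}, the product is then exactly $Q^I[F']$, where
\[
F'_\nu=(2\pi)^{-d}\int\widehat a(\eta,p)\,e^{i\eta\cdot(x-tp+\ell q/T)+i(t/T-\ell/T^2)|\eta|^2/2}F_\nu(t,x,p-\eta/T,p')\,d\eta .
\]
As $F'-aF\to0$ in $C_c^\infty$, the first limit follows. The second one is obtained by taking adjoints.
\end{proof}

\subsection{Contribution from near lenses.} Let $p''$ be the intermediate momentum and $E''=|p''|^2/2$. Multiplying two kernels \eqref{ker}, we find
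\begin{multline}\label{pair}
D^I_{zz'}[F,G](p,p')=c_zc_{z'}\,e^{i(p'\cdot y'-p\cdot y-\ell E-\ell'E')}\iint_{t'<t}e^{iT(tE-t'E')}\\
\times\int e^{ip''\cdot w-i(T(t-t')+\ell+\ell')E''}F_\nu(t,y/T,p,p'')\,G_{\nu'}(t',y'/T,p'',p')\,dp''dt'dt,
\end{multline}
where $w=\ell p+\ell'p'+y-y'$. On each sphere $|p''|={\rm const}$ the phase is linear, and Lemma~\ref{osc} yields
\begin{equation}\label{pairb}
|D^I_{zz'}[F,G](p,p')|\lesssim L^d\la w\ra^{-(d-1)/2}\mu_h(T\omega).
\end{equation}
Using the limits of $F$ and $G$, we define the symbol
\[
(F\diamond_IG)(x,p)=(2\pi)^{1-d}\sum_\nu\int_I\!\int\delta(E-E')F_\nu(t,x+tp,p,p')\,G_{\bar\nu}(t,x+tp,p',p)\,dp'dt .
\]

\begin{lemma}\label{near}
Uniformly in $I$, we have $\|D^I_{\rm near}[F,G]\|_2\lesssim h+\varepsilon h^{1/2}$. For fixed $I$, there is a symbol $g$ with $\|D^I_{\rm near}[F,G]-\Op(g)\|_2\to0$, and
\begin{equation}\label{contr}
\Bigl\|\sum_{z\sim z'}Q_z^I[F]\,Q_{z'}^I[G]-\Op(F\diamond_IG)\Bigr\|_2\to0.
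\end{equation}
\end{lemma}

\begin{proof}
The near pairs form $O(1)$ orbits under simultaneous translation by $\Gamma$. Translation by $\gamma$ keeps $w$ fixed and multiplies the factor in front of the integral in \eqref{pair} by $e^{-iq\cdot\gamma}$. We apply \eqref{poi} under the integral and then use Lemma~\ref{osc}. The sum over one orbit becomes $\sum_\xi Y_\xi$, where
\[
|Y_\xi(p,p')|\lesssim T^d\la T(q-\xi)\ra^{-N}\la w\ra^{-(d-1)/2}\mu_h(T\omega).
\]
So for any set $\Xi$ of frequencies,
\[
\Bigl\|\sum_{\xi\in\Xi}Y_\xi\Bigr\|_2^2\lesssim\sum_{\xi\in\Xi}\int J\,d\Lambda_\xi,\qquad J(q):=\int_{|m|\le1/\kappa}\la w\ra^{1-d}\mu_h(T\omega)^2dm.
\]
Here $w=(\ell+\ell')m+(\ell-\ell')q/2+y-y'$.

Suppose $|\ell+\ell'|\gtrsim L$. Then $\int\la w\ra^{1-d}dm_\perp\lesssim L^{1-d}\log T$. By \eqref{lam} and \eqref{slab}, the sum over all $\xi$ is $\lesssim hLT^{-1}\log T=\varepsilon^2h$.

Suppose $\ell'=-\ell$. Then $w=\ell q+y-y'$, and $\la w\ra^{-1}\lesssim\la\ell\xi+y-y'\ra^{-1}\la T(q-\xi)\ra$. The frequencies $\xi=n/L\ne0$ contribute at most a constant times
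\[
\frac{hL}T\sum_{0<|n|\lesssim L}|n|^{-1}\la\ell n/L+y-y'\ra^{1-d}\lesssim\varepsilon^2h,
\]
by H\"older's inequality with exponents $d$ and $d/(d-1)$. The frequency $\xi=0$ contributes $O(h^2\la y-y'\ra^{1-d})$. By \eqref{dich}, this is also $O(\varepsilon^2h)$ unless $z'=\bar z$. The first claim follows.

We have shown that $D^I_{\rm near}[F,G]=\Op(g_T)+O_2(\varepsilon h^{1/2})$, where $\Op(g_T)$ collects the terms with $z'=\bar z$ and $\xi=0$. Put $\eta=Tq$ and $t'=t-s/T$ in \eqref{pair}. Since $\Gamma_\nu$ has density $|2\pi\ell_\nu|^{-d}$,
\[
\widehat g_T(\eta,m)=(2\pi)^{-d}\sum_\nu\int_Ie^{it\eta\cdot m}\int_0^{T(t-\min I)}\!\!\int e^{is(E'-E'')+i\ell_\nu\eta\cdot(p''-m)/T}\,\widehat{F_\nu G_{\bar\nu}}(\eta)\,dp''ds\,dt .
\]
Integration by parts in $|p''|$ shows that the inner integral is $O(\la s\ra^{-2}\la\eta\ra^{-N})$. By dominated convergence, $g_T$ tends in $L^2$ to the symbol
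\[
g=(2\pi)^{-d}\sum_\nu\int_I\int_0^\infty\!\!\int e^{is(E-E')}F_\nu(t,x+tp,p,p')\,G_{\bar\nu}(t,x+tp,p',p)\,dp'ds\,dt .
\]
The sum in \eqref{contr} equals $D^I_{\rm near}[F,G]+D^I_{\rm near}[G^*,F^*]^*$. Its second term gives the same integral over $s<0$, and the two together produce $2\pi\delta(E-E')$.
\end{proof}

\subsection{Contribution from far lenses.} We call a family of operators {\it flat} if their kernels are smooth, supported in $\cA\times\cA$, and satisfy
\[
|Y(p,p')|\lessapprox T^{(d+1)/2}\la T\omega\ra^{-1}.
\]
Compare this with the kernel of $\Op(a)$, which has height $T^d$. A sum of $\lessapprox1$ uniformly flat operators is flat.

\begin{lemma}\label{chain}
Fix $k\ge1$ and amplitudes $F_1,\dots,F_k$. If $z_j$ and $z_{j+1}$ are far for all $j<k$, then $Q^{I_1}_{z_1}[F_1]\cdots Q^{I_k}_{z_k}[F_k]$ is flat, uniformly in the lenses and the intervals.
\end{lemma}

\begin{proof}
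For $k=1$ this is clear from \eqref{ker}. For $k\ge2$, let $p_0=p$ and $p_k=p'$, and let $p_1,\dots,p_{k-1}$ be the intermediate momenta, with energies $E_j$. We fix the $E_j$ and integrate over the directions. These form a product of spheres of total dimension $n=(k-1)(d-1)$. The time integrals give a factor that is $O\bigl(\prod_j\la T(E_{j-1}-E_j)\ra^{-1}\bigr)$, and so are all its angular derivatives. Up to a constant, the phase is $L\psi$, where
\[
L\psi=\sum_{j=1}^k\ell_j\,p_{j-1}\cdot p_j+\sum_{j=1}^{k-1}p_j\cdot(y_j-y_{j+1}).
\]
All derivatives of $\psi$ are $O(M)$. Its gradient on the $j$th sphere is the tangential part of the vector
\[
w_j=L^{-1}|p_j|\,(y_j-y_{j+1}+\ell_jp_{j-1}+\ell_{j+1}p_{j+1}),\qquad|w_j|\ge98\kappa^{-2}.
\]
The Hessian is block tridiagonal. Its diagonal blocks are the scalars $-w_j\cdot p_j/|p_j|$, and its other blocks have norm at most $\kappa^{-2}$. At points where $|\nabla\psi|\le1$, the diagonal entries are at least $97\kappa^{-2}$ in modulus, so the inverse Hessian has norm at most one. On a ball of radius $c/M$ about such a point, the gradient in normal coordinates therefore shrinks distances by a factor of at most two. Hence the set $\{|\nabla\psi|\le2\rho\}$ has measure $O(M^n\rho^n)$ for small $\rho$.

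Take $\rho=L^{-1/2+\epsilon}$ and cut smoothly at $|\nabla\psi|\sim\rho$. In the region $|\nabla\psi|\ge\rho$, each integration by parts gains $M^{O(1)}L^{-1}\rho^{-2}\lessapprox L^{-2\epsilon}$. Since $\epsilon>0$ is arbitrary, the angular integral is $\lessapprox L^{-n/2}\prod_j\la T(E_{j-1}-E_j)\ra^{-1}$. The integral of the last product over $E_1,\dots,E_{k-1}$ is $\lessapprox T^{1-k}\la T\omega\ra^{-1}$. Finally, $|c_z|\lesssim T^{(d+1)/2}$, and the powers of $T$ add up to
\[
k\,\tfrac{d+1}2-(k-1)\tfrac{d-1}2-(k-1)=\tfrac{d+1}2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{flat}
If $Y$ is flat and $b$ is a symbol, then
\[
|\tau(Y)|+|\tau(Y\Op(b))|\lessapprox T^{-1/2},\qquad\|Y\|_*\lessapprox T^{-1/6}.
\]
\end{lemma}

\begin{proof}
The kernel of $\Op(b)$ is bounded in $L^1(\R^{2d})$. So both traces are $\lesssim T^{-d}\sup|Y(p,p')|\lessapprox T^{(1-d)/2}$.

Let $\varphi$ be the unitary Fourier transform of a unit vector $f$, and put $Y_q(p')=Y(p'+q,p')$. Then
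\[
\la Yf_{x,\xi},f_{x,\xi}\ra=\int e^{iTx\cdot q}\int Y_q(p')\,\varphi(p'-\xi)\overline{\varphi(p'+q-\xi)}\,dp'dq .
\]
By Plancherel's theorem in $x$ and Young's inequality in $\xi$, the squared $L^2(dx\,d\xi)$ norm of this function is at most
\[
(2\pi/T)^d\int\min\bigl(\|Y_q\|_{L^2}^2,\ \|Y_q\|_{L^1}^2\,r(q)\bigr)dq,\qquad r(q):=\int|\varphi(p)\varphi(p+q)|^2dp .
\]
Here $\int r\,dq=1$. Flatness gives $\|Y_q\|^2_{L^2}\lessapprox T^d|q|^{-1}$ and $\|Y_q\|_{L^1}^2\lessapprox T^{d-1}|q|^{-2}$. We use the first bound for $|q|\le T^{-1/3}$ and the second one elsewhere, and obtain $\lessapprox T^{-1/3}$.
\end{proof}

\begin{lemma}\label{far}
If $I_1,\dots,I_n$ are consecutive intervals of length $h$, then
\[
\Bigl\|\sum_{j\le n}D^{I_j}_{\rm far}\Bigr\|_2^2\lesssim nh^2,
\]
uniformly in $n$ and $h$.
\end{lemma}

\begin{proof}
For a far pair, $|w|\ge|y-y'|/2$. Integration by parts in $p''$ shows that the inner integral in \eqref{pair} is $O(T^{-N})$ in two cases: when $t-t'\le1/M$, and when $h\ge1/M$ and $|y-y'|\ge ChT$ with $C$ large. The first case proves the lemma for $h\le1/M$.

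Let $h>1/M$ and put $Y_{zz'}=\sum_jD^{I_j}_{zz'}$. Cut the $I_j$ into pieces of length between $1/(2M)$ and $1/M$. By the first case, $Y_{zz'}$ is a sum of $O(M^2)$ products $Q_z^{J}Q_{z'}^{J'}$, up to a negligible error. Thus, for two far pairs, $\tau(Y_{z_1z_2}Y_{z_3z_4}^*)$ is a sum of $\lessapprox1$ traces of products with lenses $z_1,z_2,\bar z_4,\bar z_3$. If $z_2$ and $z_4$ are far, these traces are $\lessapprox T^{-1/2}$ by Lemmas \ref{chain} and \ref{flat}. If $z_1$ and $z_3$ are far, the same is true after a cyclic permutation. For given $z_1,z_2$, only $O(1)$ pairs $z_3,z_4$ remain. By the Cauchy--Schwarz inequality,
\[
\Bigl\|\sum_{\rm far}Y_{zz'}\Bigr\|_2^2\lesssim\sum_{\rm far}\|Y_{zz'}\|_2^2+T^{-1/3},
\]
and $T^{-1/3}\le h^2$.

Since $F^\circ$ does not depend on $t$, the kernel of $Y_{zz'}$ is that of $D_{zz'}^{I_1}$ multiplied by $\sum_{j=0}^{n-1}e^{ijhT\omega}$. The mean square of this sum over a period is $n$. So \eqref{pairb} gives
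\[
\|Y_{zz'}\|_2^2\lesssim T^{-d}L^{2d}\,|y-y'|^{1-d}\,nh/T .
\]
There are $O(M^d)$ lenses $z$. For each of them, the sum of $|y-y'|^{1-d}$ over the far lenses with $|y-y'|\le ChT$ is $O(L^{-d}hT)$. The total is $O(nh^2)$.
\end{proof}

Theorem~\ref{main} is now proved.

\section{Multiple collisions and proofs of the main results.}\label{s4}

\subsection{Products of one-collision operators.} We call an amplitude {\it regular in $I$} if its common support lies in the set where $p\cdot p'\ne0$ and $t$ is interior to $I$. For such amplitudes the time integrals can be taken over $\R$, so we drop $I$ from $Q^I[F]$ and from $\diamond_I$. Regularity is preserved by $F\mapsto F^*,\,aF,\,Fa$.

\begin{lemma}\label{reg}
Let $F$ be regular and $Q_z=Q_z[F]$. Then
\[
\|Q_z\|\lesssim M^{-1/2},\qquad\Bigl\|\sum_zQ_z^*Q_z\Bigr\|\lesssim1,\qquad\sum_z\|Q_z\|_2^2\lesssim1 .
\]
\end{lemma}

\begin{proof}
Splitting $F$ in two, we may assume that $p\cdot p'$ has a fixed sign on its support. The kernel of $Q_z^*Q_z$ is given by \eqref{pair} for the pair $(\bar z,z)$, without time ordering and with $w=-\ell q$. The time integrals give a factor $O(\la T(E-E'')\ra^{-N}\la T(E'-E'')\ra^{-N})$, with the same bound for its angular derivatives in $p''$.

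On the support, $p''\cdot p$ and $p''\cdot p'$ have the same sign, so $|p''\cdot m|\gtrsim1$. Let $q_{\tan}$ be the part of $q$ orthogonal to $p''$. From $q\cdot m=\omega$ we get $|q|\lesssim|\omega|+|q_{\tan}|$. If $|q|\ge C|\omega|$ with $C$ large, then $|q_{\tan}|\gtrsim|q|$, and integration by parts on the sphere gains $\la Lq\ra^{-N}$. Otherwise $\la T\omega\ra^{-1}\lesssim\la Lq\ra^{-1}$. In both cases,
\[
|Q_z^*Q_z(p,p')|\lesssim L^d\la T\omega\ra^{-N}\la Lq\ra^{-N}.
\]
Schur's test gives $\|Q_z\|^2\lesssim L/T$, and the trace gives $\|Q_z\|_2^2\lesssim M^{-d}$. If we first sum over an orbit by \eqref{poi}, the same argument bounds the kernel of $\sum_zQ_z^*Q_z$ by $CT^d\la Lq\ra^{-N}\sum_\xi\la T(q-\xi)\ra^{-N}$. The integral of this function in $q$ is $O(1)$, and Schur's test applies again.
\end{proof}

Let $\cP_I$ be the algebra, without unit, generated by the families $\Op(a)$ and $Q[F]$, where $a$ is a symbol and $F$ is regular in $I$. It is closed under adjoints.

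\begin{lemma}\label{alg}
Let $Y\in\cP_I$.

{\rm(i)} $\sup_{2\le s<\infty}\limsup_{T\to\infty}\|Y\|_s<\infty$.

{\rm(ii)} There are a symbol $\Ex Y$ and a flat $Z$ such that $\|Y-\Op(\Ex Y)-Z\|_2\to0$.

{\rm(iii)} If $Y'\in\cP_{I'}$ and $I,I'$ have disjoint interiors, then $\tau(YY')\to\iint\Ex Y\,\Ex Y'$.
\end{lemma}

\begin{proof}
For regular $F_1,\dots,F_k$, consider the products $Q_{z_1}[F_1]\cdots Q_{z_k}[F_k]$. Let $R[F_1,\dots,F_k]$ be their sum over the chains in which all consecutive lenses are far. Let $K[F_1,\dots,F_k]$ be their sum over the chains in which all consecutive lenses are near. Thus $R[F]=K[F]=Q[F]$, and we put $R[\emptyset]=1$. There are $O(M^{dk})\lessapprox1$ chains, so $R$ is flat for $k\ge1$ by Lemma~\ref{chain}.

In $K$, either end of a chain determines the chain up to $O(1)$ choices. We bound the inner factors in operator norm and apply the Cauchy--Schwarz inequality to the two outer ones. Lemma~\ref{reg}, used also for $F_1^*$, gives
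\begin{equation}\label{K}
\|K[F_1,\dots,F_k]\|+\|K[F_1,\dots,F_k]\|_1\lesssim M^{1-k/2},\qquad k\ge2 .
\end{equation}
By interpolation the same bound holds in every $\|\cdot\|_s$.

Expanding $\prod_j(1-\mathbf 1_{z_j\sim z_{j+1}})$, we write $R[F_1,\dots,F_k]$ as a signed sum of products of $K$'s, one product for each partition of $1,\dots,k$ into consecutive blocks. Apply this to $2k$ copies of $F=F^*$ and take the trace. The partition into singletons gives $\|Q[F]\|_{2k}^{2k}$. Every other partition has at most $2k-2$ singletons. By Lemma~\ref{flat}, \eqref{K} and H\"older's inequality,
\[
\|Q[F]\|_{2k}^{2k}\le C_k(1+\|Q[F]\|_{2k})^{2k-2}.
\]
So $Q[F]$ is bounded in each $\|\cdot\|_s$, $2\le s<\infty$. This extends to all regular $F$ by taking real and imaginary parts, and then to $\cP_I$ and to all $R$'s.

For families with these bounds, write $Y\equiv Y'$ if $\|Y-Y'\|_2\to0$. By interpolation, the difference then tends to zero in every $\|\cdot\|_s$ with $2\le s<\infty$. Therefore $\equiv$ respects products. Inclusion and exclusion gives the identity
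\[
Q[F_1]R[F_2,\dots,F_k]=R[F_1,\dots,F_k]+\sum_{j=2}^k(-1)^jK[F_1,\dots,F_j]\,R[F_{j+1},\dots,F_k].
\]
By \eqref{K} and \eqref{contr}, for $k\ge2$ it reduces to
\begin{equation}\label{wick}
Q[F_1]R[F_2,\dots,F_k]\equiv R[F_1,\dots,F_k]+\Op(F_1\diamond F_2)\,R[F_3,\dots,F_k].
\end{equation}
Since $(aF_1)\diamond F_2=a\,(F_1\diamond F_2)$, relations \eqref{mod} and \eqref{wick} imply
\begin{equation}\label{mod2}
\Op(a)R[F_1,\dots,F_k]\equiv R[aF_1,F_2,\dots,F_k],\qquad Q[F]\Op(a)\equiv R[Fa].
\end{equation}
By induction on the length of a monomial, each $Y\in\cP_I$ is equivalent to some $\Op(a)$ plus a finite sum of $R$'s whose amplitudes are regular in $I$. This is (ii). By Lemma~\ref{flat},
\begin{equation}\label{E}
\tau(Y\Op(b))\to\iint(\Ex Y)\,b\qquad\text{for every symbol }b .
\end{equation}

For (i), it is enough to treat $Y=Q[F]$ with $F=F^*$. Give $\Op(a)$ the weight $\sup|a|$, and give $R[G_1,\dots,G_j]$ the weight $\prod_i\sup|G_i|$, computed for the limits of the amplitudes. We have $\sup|F\diamond G|\le C_F\sup|G|$. By \eqref{wick} and \eqref{mod2}, multiplication by $Y$ on the left turns one such term into at most two, and multiplies the weight by at most a constant. Hence $\sup|\Ex(Y^k)|\le C^k$. Choose a symbol $e$ with $eF=F$. Then $\Op(e)Y\equiv Y$, and \eqref{E} gives
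\[
\tau(Y^{2k})=\tau(\Op(e)Y^{2k})+o(1)\le C^{2k}\|e\|_{L^1}+o(1).
\]

For (iii), by (ii) and Lemma~\ref{flat} we only need to show that $\tau(RR')\to0$, where $R=R[F_1,\dots,F_k]$ comes from $I$ and $R'=R[G_1,\dots,G_j]$ comes from $I'$. The time supports are disjoint, so $F_k\diamond G_1=0$. Induction on $k$ with \eqref{wick} then gives $RR'\equiv R[F_1,\dots,F_k,G_1,\dots,G_j]$, which is flat. Choosing $e$ with $eF_1=F_1$, we get $\tau(RR')=\tau(\Op(e)RR')+o(1)\to0$.
\end{proof}

Let $\cH_I$ be the closure of $\cP_I$ in the seminorm $\limsup_T\|\cdot\|_2$. By \eqref{E}, $\|\Ex Y\|_{L^2}\le\limsup_T\|Y\|_2$. So $\Ex$ extends to a map from $\cH_I$ to $L^2(\R^d\times\cA)$. Both \eqref{E} and (iii) remain true for the closures. By (ii) and Lemma~\ref{flat},
\begin{equation}\label{star}
\|Y-\Op(\Ex Y)\|_*\to0\qquad\text{for all }Y\in\cH_I .
\end{equation}

\subsection{Approximation of the propagator.} Introduce the unitary operators
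\[
U_I=e^{-i\Omega_I},\qquad\Omega_I=Q^I+\tfrac1{2i}\bigl(D^I-(D^I)^*\bigr),
\]
and put $\delta_h=h+\varepsilon h^{1/2}$. Note that $\delta_h\lesssim h^{1/2}$.

\begin{lemma}\label{sew}
Uniformly in $I$,
\begin{gather}
U_I=1-iQ^I+O_2(\delta_h)=1-iQ^I-D^I+O_1(h^{1/2}\delta_h),\label{U}\\
\|W_I-U_I\|_1\lesssim h^{3/2}+o(1).\label{WU}
\end{gather}
\end{lemma}

\begin{proof}
We have $Q^2=D+D^*=O_2(\delta_h)$ by Theorem~\ref{main}. For self-adjoint operators, Duhamel's formula gives
\begin{equation}\label{lip}
\|e^{-i\Omega}-e^{-i\Omega'}\|_s\le\|\Omega-\Omega'\|_s .
\end{equation}
Therefore $e^{-ir\Omega}=e^{-irQ}+O_2(\delta_h)=1-irQ+O_2(\delta_h)$ for $0\le r\le1$. Substituting this into $U=1-i\Omega\int_0^1e^{-ir\Omega}dr$, we get $U=1-i\Omega-Q^2/2+O_1(h^{1/2}\delta_h)$. That is \eqref{U}.

Let $I_-$ and $I_+$ be the left and right halves of $I$. Then $D^I=D^{I_+}+D^{I_-}+Q^{I_+}Q^{I_-}$. By \eqref{U},
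\[
U_{I_+}U_{I_-}=U_{I_+}+U_{I_-}-1+(U_{I_+}-1)(U_{I_-}-1)=U_I+O_1(h^{3/2}+\varepsilon h).
\]
Since $W_I=W_{I_+}W_{I_-}$ and all these operators are unitary,
\[
\|W_I-U_I\|_1\le\|W_{I_+}-U_{I_+}\|_1+\|W_{I_-}-U_{I_-}\|_1+C(h^{3/2}+\varepsilon h).
\]
We iterate $O(\log T)$ times, until the intervals $J$ are shorter than $1/T$. Because $\|\mathcal V(t)\|+\|\mathcal V(t)\|_2\lesssim T^{1/2}$, Duhamel's expansion gives $W_J=1-iQ^J-D^J+O_1(|J|^3T^{3/2})$. Comparing with \eqref{U} and adding all errors, we obtain
\[
\|W_I-U_I\|_1\lesssim h^{3/2}+\varepsilon\log T+T^{-1/2}.
\]
By \eqref{P}, $\varepsilon\log T\to0$.
\end{proof}

\begin{lemma}\label{inH}
For every symbol $a$, both $W_I^*\Op(a)W_I$ and $W_I\Op(a)W_I^*$ belong to $\cH_I$.
\end{lemma}

\begin{proof}
Let $\Omega\in\cP_I$ be self-adjoint. By Lemma~\ref{alg}(i), the Taylor series of $e^{-i\Omega}-1$ converges in $\limsup_T\|\cdot\|_s$ for every $2\le s<\infty$. By H\"older's inequality, the lemma is therefore true if $W_I$ is replaced by a finite product of such exponentials. So it suffices to approximate $W_I$ by these products in $\limsup_T\|\cdot\|_2$. For unitary operators, $\|U-U'\|_2^2\le2\|U-U'\|_1$, so small errors in $\|\cdot\|_1$ are acceptable too.

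Cut $I$ into $n$ equal intervals $J$. By \eqref{WU}, the ordered product of the $U_J$ differs from $W_I$ by $O_1(n^{-1/2}+o(1))$. In view of \eqref{lip}, it remains to write $Q^J$ and $D^J$ as elements of $\cP_J$ plus errors that are arbitrarily small in $\limsup_T\|\cdot\|_1$ or $\limsup_T\|\cdot\|_2$.

For $Q^J$, multiply $F^\circ$ by a smooth function of $p\cdot p'$, with values in $[0,1]$, that vanishes near zero and equals one outside $[-\delta,\delta]$. By Lemma~\ref{one}, the error is $O_2(\delta^{1/4})$. Next, replace $\mathbf 1_J(t)$ by a smooth function supported inside $J$ that is monotone on the two end intervals of length $\delta'$ and equals one between them. At each end, the difference is an average of indicators of intervals of length at most $\delta'$. So this error is at most $C_\delta\sqrt{\delta'}$ in $\|\cdot\|_2$. The new amplitude is regular, and hence $Q^J\in\cH_J$.

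For $D^J$, cut $J$ into $n'$ equal intervals $J_i$ and write
\[
D^J=\sum_{i>j}Q^{J_i}Q^{J_j}+\sum_iD^{J_i}_{\rm near}+\sum_iD^{J_i}_{\rm far}.
\]
The last sum is $O_2(1/\sqrt{n'})$ by Lemma~\ref{far}. The middle one lies in $\cH_J$ by Lemma~\ref{near}. The first one is approximated in $\|\cdot\|_1$ by approximating each factor in $\|\cdot\|_2$.
\end{proof}

\subsection{Identification of the limit.}\

\noindent{\it Proof of Theorem \ref{t3}.} Define
\[
\cT_Ia:=\Ex\bigl(W_I^*\Op(a)W_I\bigr).
\]
By \eqref{E}, we have $\|\cT_Ia\|_{L^2}\le\|a\|_{L^2}$ and $\|\cT_Ia\|_{L^1}\le\|a\|_{L^1}$, and we extend $\cT_I$ by continuity.

Suppose $I'$ begins where $I$ ends. Let $A=\Op(a)$ and $B=\Op(b)$ for symbols $a,b$. By Lemmas \ref{inH} and \ref{alg}(iii),
\[
\tau(W_{I\cup I'}^*AW_{I\cup I'}B)=\tau(W_{I'}^*AW_{I'}\cdot W_IBW_I^*)\to\iint(\cT_{I'}a)\,\Ex(W_IBW_I^*).
\]
By \eqref{E} and cyclicity of the trace, $b\mapsto\Ex(W_IBW_I^*)$ is the transpose of $\cT_I$. We have obtained the Markov property
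\begin{equation}\label{mark}
\cT_{I\cup I'}=\cT_I\cT_{I'} .
\end{equation}

We now compute $\cT_I$ for a short interval. By Lemma~\ref{sew},
\[
W_I^*AW_I=A+i(QA-AQ)-D^*A-AD+QAQ+O_1\bigl((h^{3/2}+o(1))\|A\|\bigr),
\]
with $Q=Q^I$ and $D=D^I$. Multiply by $B$ and take the trace. Both $AB$ and $BA$ differ from $\Op(ab)$ by $o(1)$ in $\|\cdot\|_2$. So the linear term tends to zero, and
\[
\tau\bigl((D^*A+AD)B\bigr)=\tau\bigl(Q^2\Op(ab)\bigr)+o(1).
\]
By \eqref{mod}, $\tau(QAQB)=\tau\bigl(Q\,Q^I[aF^\circ]\,B\bigr)+o(1)$. In the last two traces, far pairs of lenses contribute $o(1)$ by Lemmas \ref{chain} and \ref{flat}, and near pairs are given by \eqref{contr}. As $b$ is arbitrary,
\[
\bigl\|\cT_Ia-a-F^\circ\diamond_I(aF^\circ)+a\,(F^\circ\diamond_IF^\circ)\bigr\|_{L^1}\lesssim h^{3/2}\|a\|_{L^\infty}.
\]
Let $\Phi_ta(x,p)=a(x+tp,p)$. We insert the formula for $F^\circ$ and use $\frac12\sum_\nu|\phi_\nu|^2\to\varrho$. If $\chi=1$ on the support of $a$, the last bound becomes
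\begin{equation}\label{gen}
\Bigl\|\cT_Ia-a-\int_I\Phi_t\,\mathcal C\,\Phi_{-t}a\,dt\Bigr\|_{L^1}\lesssim h^{3/2}\|a\|_{L^\infty},
\end{equation}
where $\mathcal C$ is the collision operator in \eqref{Bol}.

Fix such an $a$ and $t\le t_0$. The symbols $b_s=\Phi_s\cS_{t-s}a$ are uniformly bounded, $\chi=1$ on their supports, and $\partial_sb_s=-\Phi_s\mathcal C\Phi_{-s}b_s$. So \eqref{gen} gives $\|\cT_{[s,s+h]}b_{s+h}-b_s\|_{L^1}\lesssim h^{3/2}$. We add $t/h$ such estimates using \eqref{mark} and the $L^1$ contraction property, and let $h\to0$. This yields $\cT_{[0,t]}\Phi_ta=\cS_ta$. On the other hand,
\[
e^{iTt\widetilde H}\Op(a)e^{-iTt\widetilde H}=W_{[0,t]}^*\Op(\Phi_ta)W_{[0,t]} .
\]
By Lemma~\ref{inH} and \eqref{star}, $\|\Err(t,a)\|_*\to0$ for each $t$, with $\widetilde H$ in place of $H$. The convergence is uniform on $[0,t_0]$, since Lemma~\ref{sew} gives $\|W_I-1\|_2\lesssim h^{1/2}+o(1)$ uniformly in $I$. As explained in Section~\ref{s2}, this proves the theorem.\qed

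\begin{corollary}\label{loc}
Suppose the $v_n$ are bounded uniformly in $n$ and $T$. Suppose that, for every small $\delta>0$, they coincide on $\{\delta^2T/2\le|n|\le2T/\delta\}$ with coefficients from Theorem~\ref{t3} whose density satisfies $\varrho_\delta\le1$ everywhere and $\varrho_\delta=1$ on $\{\delta^2\le|x|\le1/\delta\}$. Then the Boltzmann limit holds with $\varrho=1$.
\end{corollary}

\begin{proof}
Since $\|\Err(t,a)\|_*\le2\|a\|_{L^2}$, we may assume that $a$ vanishes near $x=0$. By the decay of $u$ and Lemma~\ref{cut}(b), the two quantum evolutions of $\Op(a)$ are close in $\|\cdot\|_2$ when $\delta$ is small and $T$ is large. By Duhamel's formula, the two Boltzmann evolutions differ in $L^2$ by at most $\int_0^{t_0}\|(1-\varrho_\delta)\mathcal C\cS_sa\|_{L^2}ds$, where $\mathcal C$ and $\cS$ have density one. This tends to zero with $\delta$.
\end{proof}

\noindent{\it Proof of Theorem \ref{t1}.} It suffices to find, in any sequence $T\to\infty$, a subsequence along which \eqref{BL} holds. Write $T=c_T4^J$ with $1\le c_T<4$. Choose the subsequence so that $c_T$ converges and each difference $\lfloor\sqrt{J+k}\rfloor-\lfloor\sqrt J\rfloor$, $k\in\Z$, is eventually constant. Given $\delta$, keep in \eqref{expl} only the terms $j=J+k$ with $|k|\le k_0$, where $k_0$ is large. The result has the form required in Theorem~\ref{t3}, with
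\[
\phi_k(x)=\phi(c_T4^{-k}x),\qquad P=P_{J+k_0},\qquad\theta_k=P_{J+k}/P,\qquad\beta_k=0 .
\]
The $\theta_k$ are distinct because $P_{j+1}/P_j\in\{2,4\}$. The ratio $T/P$ is comparable to $2^{\sqrt J}$, so \eqref{P} holds. Now apply Corollary~\ref{loc}.\qed\medskip

\noindent{\it Proof of Theorem \ref{t2}.} (a) The sequence $e^{2\pi i\alpha_0|n|^2}$ is periodic, and its period is a power of two. Hence it is a finite sum $\sum_jG_je^{2\pi i\beta_j\cdot n}$ with distinct dyadic rational $\beta_j\in[0,1)^d$, and $\sum_j|G_j|^2=1$ by Parseval's identity. Apply Corollary~\ref{loc} with $\theta_j=1$ and $\phi_j=G_j\zeta$, where $\zeta\in C_c^\infty$, $0\le\zeta\le1$, and $\zeta=1$ on $\{|x|\le2/\delta\}$.

(b) Take $a_1,a_2,\ldots\in\cD$ dense in $L^2$. Let $O_k$ be the set of $\alpha$ for which some $T>k$ satisfies
\[
\max_{j\le k}\ \sup_{0\le t\le k}\|\Err(t,a_j)\|_*<1/k .
\]
For fixed $T$, the group $e^{-isH}$ is strongly continuous in $\alpha$, locally uniformly in $s$. Since $\Op(a_j)$ is Hilbert--Schmidt, $O_k$ is open. Part (a) with $T=P(\log P)^5$ shows that $O_k$ contains $\alpha_0+1/P$ for each dyadic rational $\alpha_0$ and all large powers of two $P$. So $O_k$ is dense, and $\bigcap_kO_k$ is a dense $G_\delta$ set. For $\alpha$ in this set we get a sequence $T_k$ that works for all $a_j$. It works for all $a\in\cD$ because $\|\Err(t,a)\|_*\le2\|a\|_{L^2}$.\qed

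\section{Creation of an echo.}\label{s5}

The norm $\|\cdot\|_*$ in \eqref{BL} cannot be replaced by the operator norm, whatever the coefficients are. The reason is Loschmidt's reversibility argument. Let $\varrho=1$ and $\Sigma(p)=\int\sigma(p,p')dp'$.

\begin{lemma}
Suppose $t>0$ and $\Sigma(\xi_0)>0$ for some $\xi_0\ne0$. Then there are $a\in\cD$ and unit vectors $f_T$ such that $\liminf_{T\to\infty}\la\Err(t,a)f_T,f_T\ra>0$.
\end{lemma}

\begin{proof}
Let $0\le a\le1$ be supported in the $\delta$-ball about $(0,\xi_0)$, with $a(0,\xi_0)=1$. Let $g$ be the Gaussian from \eqref{aw}, and take $f_T=e^{iTtH}g_{0,\xi_0}$. The first term of $\la\Err(t,a)f_T,f_T\ra$ tends to $1$. The second is at most $\sup\cS_ta+o(1)$ in modulus. With the gain operator $\mathcal G=\mathcal C+\Sigma$, Duhamel's formula gives
\[
\cS_ta=e^{-t\Sigma}\Phi_ta+\int_0^t\cS_{t-s}\,\mathcal G\,e^{-s\Sigma}\Phi_sa\,ds\le e^{-t\Sigma(\xi_0)}+O(\delta),
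\]
because $\mathcal G$ integrates here over a cap of area $O(\delta^{d-1})$. The right-hand side is less than $1$ for small $\delta$.
\end{proof}

For the potential \eqref{expl}, Theorem~\ref{t1} shows that this echo is destroyed by a suitable shift $(x,\xi)$ of size $o(1)$.

\section{Appendix.}

\noindent{\it An oscillatory integral.} We use stationary phase and van der Corput's lemma in their usual forms \cite[Chapter VIII]{St}.

\begin{lemma}\label{osc}
Let $B(t,t',p'')$ be smooth and supported in a fixed compact subset of $\R^2\times\cA$. For all $w\in\R^d$ and all real $E,E',s_0$,
\begin{multline*}
\Bigl|\iint_{t,t'\in I,\ t'<t}e^{iT(tE-t'E')}\int e^{ip''\cdot w-i(T(t-t')+s_0)E''}B\,dp''dt'dt\Bigr|\\
\lesssim T^{-1}\la w\ra^{-(d-1)/2}\mu_h(T(E-E'))\,\|B\|_{C^k},
\end{multline*}
where $k$ depends only on $d$.
\end{lemma}

\begin{proof}
Expand $B$ in a Fourier integral in $(t,t')$. This only shifts $TE$ and $TE'$, and $\mu_h(s+s')\lesssim\la s'\ra\mu_h(s)$. So we may assume that $B=B(p'')$. Let
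\[
G=\sup_{e,s_1,s_2\in\R}\Bigl|\int_{s_1}^{s_2}e^{ise}\int e^{ip''\cdot w-i(s+s_0)E''}B\,dp''ds\Bigr| .
\]
Substitute $t=t'+s/T$. Integrating first in $s$, we bound the left-hand side by $hG/T$. Integrating first in $t'$, we bound it by $2G/(T^2|E-E'|)$. It remains to prove that $G\lesssim\la w\ra^{-(d-1)/2}$.

By stationary phase, the integral of $e^{ip''\cdot w}B$ over the sphere $|p''|=r$ equals $\la w\ra^{-(d-1)/2}\sum_\pm e^{\pm ir|w|}b_\pm(r)$. Here $b_\pm$ are supported in $[\kappa,1/\kappa]$ and bounded in $C^1$, uniformly in $w$. After integration in $s$, we need a uniform bound for
\[
{\rm p.v.}\int e^{i\psi(r)}\frac{b_\pm(r)}{e-r^2/2}\,dr,
\]
where $\psi$ is a real quadratic polynomial. This is trivial unless $e=r_0^2/2$ with $\kappa/2\le r_0\le2/\kappa$. In that case we freeze the amplitude at $r_0$, with error $O(1)$, and are left with a bounded multiple of
\[
{\rm p.v.}\int_{-1}^1e^{i(c_2r^2+c_1r)}\frac{dr}r=2i\int_0^1e^{ic_2r^2}\,\frac{\sin c_1r}r\,dr .
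\]
For $r\le|c_2|^{-1/2}$ we replace $e^{ic_2r^2}$ by $1$, with error $O(1)$, and the sine integral is bounded. The remaining part is $O(1)$ by van der Corput's lemma for the second derivative.
\end{proof}

\noindent{\it Cutoffs.} In the next lemma, $V$ and $V'$ are arbitrary real potentials, bounded uniformly in $T$. Let $H=H_0+T^{-1/2}V$, $a\in\cD$ and $A=\Op(a)$. For a second operator $H'$, put
\[
\mathrm{dist}(H,H')=\limsup_{T\to\infty}\ \sup_{|s|\le t_0T}\|e^{isH}Ae^{-isH}-e^{isH'}Ae^{-isH'}\|_2 .
\]

\begin{lemma}\label{cut}
{\rm(a)} If $\|V\|_{L^2}\lesssim T^{d/2}$ and $H'=H_0+T^{-1/2}\chi V\chi$, then $\mathrm{dist}(H,H')\le C\kappa$ for small $\kappa$, with $C$ independent of $\kappa$.

{\rm(b)} Let $a$ vanish near $x=0$, and let $H'=H_0+T^{-1/2}V'$. If $V-V'=o(T^{-1/2})$ uniformly on $\{\delta^2T\le|x|\le T/\delta\}$, then $\mathrm{dist}(H,H')\le C|\log\delta|^{-1/4}$ for small $\delta$, with $C$ independent of $\delta$ and $V'$.
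\end{lemma}

\begin{proof}
Since $A^*$ is of the same type as $A$, it suffices to estimate $\|(e^{-isH}-e^{-isH'})A\|_2$. Take a real $\eta\in C_c^\infty(0,\infty)$ such that $\eta(|p|^2/2)=1$ near the support of $a$. Both $\eta(H)$ and $\eta(H')$ differ from $\eta(H_0)$ by $O(T^{-1/2})$ in norm. So multiplying $A$ by either of them changes it by $o(1)$ in $\|\cdot\|_2$.

(a) Write $1-\chi=\chi_0+\chi_\infty$, with $\chi_0$ supported in $|p|\le2\kappa$ and $\chi_\infty$ in $|p|\ge1/(2\kappa)$. Let $G=H_0+T^{-1/2}X$ be $H$ or $H'$. For $j\in\{0,\infty\}$, the operator $Y=\eta(G)\chi_j$ satisfies
\[
GY-YH_0=T^{-1/2}\eta(G)X\chi_j .
\]
In this equation $G$ can be restricted to its spectral subspace for $\operatorname{supp}\eta$, where $G$ and $G^{-1}$ are bounded. Likewise, $H_0$ can be restricted to the subspace where $H_0\le2\kappa^2$ if $j=0$, and where $H_0\ge1/(8\kappa^2)$ if $j=\infty$. We solve for $Y$ by a Neumann series, inverting $G$ in the first case and $H_0$ in the second. This gives
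\[
\|\eta(G)\chi_0\|_2\lesssim T^{-1/2}\|V\chi_0\|_2\lesssim\kappa^{d/2}T^{-1/2},\qquad\|\eta(G)\chi_\infty\|\lesssim\kappa^2T^{-1/2},
\]
with constants independent of $\kappa$. Now $H-H'=T^{-1/2}\bigl((1-\chi)V+\chi V(1-\chi)\bigr)$. So $\eta(H)(H-H')\eta(H')$ is the sum of an $O_2(\kappa/T)$ term and a term of operator norm $O(\kappa/T)$. By Duhamel's formula,
\[
\|\eta(H)(e^{-isH}-e^{-isH'})\eta(H')A\|_2\lesssim\kappa\,(\|A\|+\|A\|_2).
\]
The two factors $\eta$ can be removed at the cost $o(1)$.

(b) Take a smooth $0\le\vartheta_1\le1$ that equals one on $|x|\le1/(2\delta)$, vanishes for $|x|\ge1/\delta$, and has $|\nabla\vartheta_1|\lesssim\delta$. Take a smooth $0\le\vartheta_0\le1$ that equals one on $|x|\le\delta^2$, vanishes for $|x|\ge\delta$, and has $\|\nabla\vartheta_0\|_{L^2}\lesssim|\log\delta|^{-1/2}$. Such a function exists because $d\ge2$. Let $\vartheta$ be multiplication by $(\vartheta_1-\vartheta_0)(x/T)$. Then $\|\vartheta A-A\|_2\to0$, and
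\[
H'\vartheta-\vartheta H=T^{-1}(\nabla\vartheta_0-\nabla\vartheta_1)(x/T)\cdot\nabla+o(T^{-1}),
\]
where the error is in operator norm.

We have $|e^{-H}f|\le Ce^{-H_0}|f|$ pointwise. So $\eta(H)$ and $(H+1)\eta(H)$ are bounded from $L^2$ to $L^2\cap L^\infty$. The same is true for
\[
\nabla\eta(H)=\nabla(H_0+1)^{-1}(H+1-T^{-1/2}V)\eta(H),
\]
because $\nabla(H_0+1)^{-1}$ is convolution with an integrable function. Hence
\[
\|(\nabla\vartheta_0)(x/T)\cdot\nabla\eta(H)\|_2\lesssim|\log\delta|^{-1/2},\qquad\|(\nabla\vartheta_1)(x/T)\cdot\nabla\eta(H)\|\lesssim\delta .
\]
Duhamel's formula for $(\vartheta e^{-isH}-e^{-isH'}\vartheta)\eta(H)A$ now gives
\[
\|\vartheta e^{-isH}A-e^{-isH'}A\|_2\lesssim|\log\delta|^{-1/2}+o(1).
\]
Finally, $(1-\vartheta)^2\le1-\vartheta^2$, and therefore
\[
\|(1-\vartheta)e^{-isH}A\|_2^2\le\|A\|_2^2-\|\vartheta e^{-isH}A\|_2^2\lesssim|\log\delta|^{-1/2}+o(1).\qedhere
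\]
\end{proof}

\end{document}
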